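\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\IA}{\mathrm{IA}}
\newcommand{\Aut}{\mathrm{Aut}\,}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\sq}{\mathrm{sq}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\tL}{\widetilde{\Lambda}^2}
\newcommand{\tU}{\widetilde{U}}
\newcommand{\step}[1]{\par\vspace{0.7em}{\bf Step #1.}}

\begin{document}

\title[The second homology of the IA-automorphism group]
{The second integral homology group of the IA-automorphism group of a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the second integral homology group of the IA-automorphism group of a free group of sufficiently
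large rank, as a module over the general linear group. Its torsion subgroup is a non-trivial elementary abelian $2$-group.
\end{abstract}

\maketitle

\section{Introduction}\label{S1}

Write $F_n$ for the free group on $x_1,\ldots,x_n$, $H$ for its abelianization with basis $e_1,\ldots,e_n$, and $H^*$ for the
dual of $H$. The kernel $\IA_n$ of $\Aut F_n\to GL(n,\Z)$ is called the IA-automorphism group.
Magnus \cite{Mag} showed that it is generated by the automorphisms $x_i\mapsto x_jx_ix_j^{-1}$ and $x_i\mapsto x_i[x_j,x_k]$.
Cohen and Pakianathan, Farb, and Kawazumi \cite{Kaw} independently identified its abelianization with
\[ U:=H^*\otimes\Lambda^2H. \]
The second homology group is much harder to describe. Krsti\'c and McCool \cite{KM} proved that $\IA_3$ is not finitely
presentable, and Bestvina, Bux and Margalit \cite{BBM} proved that $H_2(\IA_3,\Z)$ has infinite rank.
Our aim is to compute $H_2(\IA_n,\Z)$ for large $n$.

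Two kinds of results on this group are known. The first concerns its image in $H_2(U,\Z)=\Lambda^2U$.
Pettet \cite{Pet} determined the image rationally. By the work of Satoh \cite{Sa1,Sa2} on the second lower central quotient
of $\IA_n$, the sequence
\begin{equation}
 H_2(\IA_n,\Z)\longrightarrow\Lambda^2U\longrightarrow H^*\otimes\mathcal{L}_3\longrightarrow S^2H\longrightarrow0 \label{eq1}
\end{equation}
is exact for $n\geq3$. Here $\mathcal{L}_3$ is the degree three part of the free Lie ring on $H$, the second map is the bracket of
derivations, and the third is Morita's trace. The second result is due to Day and Putman \cite{DP}, who found a finite
generating set of $H_2(\IA_n,\Z)$ as a $GL(n,\Z)$-module. Neither result determines the kernel of the first map of (\ref{eq1}).
Habiro and Katada \cite{HK} computed the stable rational cohomology of $\IA_n$ under the hypothesis that it is an algebraic
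representation, and their answer predicts that this kernel is a torsion group.

To describe the kernel, consider the vector fields $\sum_if_i\,\partial/\partial e_i$ whose coefficients $f_i$ are quadratic forms
in $(\Z/2)[e_1,\ldots,e_n]$, and set
\[ K:=\Big\{\sum_if_i\frac{\partial}{\partial e_i}\ \Big|\ \sum_i\frac{\partial f_i}{\partial e_i}=0\Big\}\Big/
      \Big\{\sum_{i,j}a_{ij}e_j^2\frac{\partial}{\partial e_i}\ \Big|\ \sum_ia_{ii}=0\Big\}. \]
We prove

\begin{thm}\label{T1}
For all sufficiently large $n$, there is an exact sequence of $GL(n,\Z)$-modules
\[ 0\to K\to H_2(\IA_n,\Z)\to\Lambda^2U\to H^*\otimes\mathcal{L}_3\to S^2H\to0. \]
In particular, with $d=n^2(n-1)/2$,
\[ H_2(\IA_n,\Z)\cong\Z^{\oplus r}\oplus(\Z/2)^{\oplus(d-n+1)},\qquad r=\binom d2-\frac{n^2(n^2-1)}3+\binom{n+1}2. \]
\end{thm}

Theorem \ref{T2} below also identifies the extension. It follows that, for large $n$, the groups $H^2(\IA_n,\Z)$ and
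$H^2(\IA_n,\Z/p)$, $p$ an odd prime, are spanned by cup products of classes of degree one, and that $H^2(\IA_n,\Z/2)$ is not.
Our proof uses a noetherian argument, and gives no explicit lower bound for $n$.

For the Torelli group of a surface of large genus, Minahan and Putman \cite{MP} recently computed the second rational homology,
and Gaifullin \cite{Gai} proved that the integral homology is finitely generated in a stable range.

We now outline the proof. First we show that the groups $H_2(\IA_n,\Z)$ form a finitely generated FI-module.
As in \cite{Gai}, this comes from the unipotence of transvections and a bounded generation argument. We obtain the unipotence
from the generators of \cite{DP}. Next we pass to $n=\infty$, and study $H_2(\IA_\infty,\Z)$ through the twisted homology of
$\Aut F_\infty$ and $GL(\infty,\Z)$ with coefficients in tensor products of $H$ and $H^*$. Over $\Q$, this is the method of
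Kupers and Randal-Williams \cite{KRW} and of \cite{HK}. Over $\Z$ the modules are not semisimple, so we have to control
both the zeroth and the first twisted homology. The $2$-torsion appears because the first twisted homology of
the image of $H_2(\IA_\infty,\Z)$ in $\Lambda^2U$ is larger than $K_3(\Z)$ and the Mac Lane homology of $\Z$ can account for.

In Section \ref{S2}, we construct the module which turns out to be $H_2(\IA_n,\Z)$, and compute the twisted homology groups
that we need. In Section \ref{S3}, we prove Theorem \ref{T1}.

\tableofcontents

\section{Preliminaries for the computation}\label{S2}

Homology groups have integer coefficients unless others are shown. We write $A/2$ for $A\otimes\Z/2$, and $\tau$ for the
interchange of two tensor factors. Set $T^{p,q}:=H^{\otimes p}\otimes(H^*)^{\otimes q}$.

\vspace{1em}

We begin with the construction. For an abelian group $A$, let $\tL A$ be the cokernel of $1+\tau$ on $A\otimes A$, and let
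$a\wedge b$ be the class of $a\otimes b$. The formula $\sq(a):=a\wedge a$ defines an injection $A/2\to\tL A$ with cokernel
$\Lambda^2A$. Putting $\g:=H^*\otimes H/2$ and $\tU:=H^*\otimes\tL H$, we get an exact sequence
\begin{equation}
 0\to\g\to\tU\to U\to0,\qquad u\mapsto\bar u. \label{eq2}
\end{equation}
The group $\tU/2=H^*\otimes S^2(H/2)$ is the space of quadratic vector fields of Section \ref{S1}.
A matrix $A\in\g$ acts on it by
\[ A*u:=(A\otimes1+1\otimes A)\circ u+u\circ A. \]
For $B\in\g\subset\tU/2$ the first term vanishes, and so $A*B=BA$. Set $P:=\tL\tU$, and let $\Omega$ be the cokernel of
\[ \mu:\g\otimes\tU\to P,\qquad\mu(A\otimes u):=A\wedge u+\sq(A*u). \]

We embed $\Lambda^2H$ in $H\otimes H$ by $1-\tau$. For $u\in U$, write $u(e_i)=\sum u_i^{jk}e_j\otimes e_k$, and put
\[ \dv u:=\sum_{i,k}u_i^{ik}e_k,\qquad c(u,v):=\sum_{i,j,k,l}u_j^{il}v_i^{jk}\,e_l\wedge e_k\in\tL H. \]
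Define $\psi:P\to\tL H$ by
\[ \psi(u\wedge v):=c(\bar u,\bar v)+u(\dv\bar v)-v(\dv\bar u). \]
Let $D:=H^*\otimes\mathcal{L}_3\subset T^{3,1}$, and let $\Phi:D\to H\otimes H$ be the contraction of $H^*$ with the first factor $H$.
Morita's trace is the composite of $\Phi$ with the projection onto $S^2H$. Expanding the bracket of two derivations, we find
$\Phi([\bar u,\bar v])=(1-\tau)\psi(u\wedge v)$. Hence the bracket and $\psi$ together define a map from $P$ to
\[ L:=\{(y,z)\in D\oplus\tL H\mid\Phi(y)=(1-\tau)z\}. \]
Finally, let $W$ be the kernel of the bracket $\Lambda^2U\to D$.

\begin{lem}\label{L1}
Let $n\geq3$, and let $\mathfrak{sl}\subset\g$ consist of the matrices of trace zero.
\begin{enumerate}
\item[(i)] The kernel of $\Omega\to\Lambda^2U$ is $V:=(\tU/2)/\mathfrak{sl}$, embedded by $\sq$.
\item[(ii)] The map $P\to L$ induces a surjection $\Omega\to L$. Its kernel $X$ fits into an exact sequence $0\to K\to X\to W\to0$.
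\end{enumerate}
\end{lem}

\begin{proof}
(i) The kernel of $P\to\Lambda^2U$ is spanned by the elements $A\wedge u$ and $\sq(u)$, so its image in $\Omega$ is that of
$\sq(\tU/2)$. An element $\mu(y)$ lies in $\sq(\tU/2)$ exactly when $y$ vanishes in $\Lambda^2\tU$.
Since (\ref{eq2}) splits over $\Z$, this means that $y$ is a sum of elements $A\otimes A$ with $A\in\g$.
We have $\mu(A\otimes A)=\sq(A+A^2)$, and the matrices $A+A^2$ span $\mathfrak{sl}$.

(ii) In $H/2\subset\tL H$ we have
\begin{equation}
 \psi(A\wedge u)=A(\dv\bar u),\qquad\psi(\sq(u))=\dv\bar u, \label{eq3}
\end{equation}
the latter because $\sum_{i,j}u_j^{ik}u_i^{jk}\equiv\sum_iu_i^{ik}\pmod2$. The divergence of $A*u$ is $A(\dv\bar u)$, and
hence $\psi\mu=0$. The map $\Omega\to L$ sends $V$ onto $H/2\subset L$ with kernel $K$. By (\ref{eq1}), the induced map
$\Lambda^2U\to L/(H/2)$ is onto with kernel $W$.
\end{proof}

\vspace{0.5em}

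For the rest of this section we take $n=\infty$. That is, every group and module is replaced by its direct limit over $n$.
In particular, $H^*$ is the free abelian group on $e_1^*,e_2^*,\ldots$.
Let $\St$ be the Steinberg group of $\Z$, and let $G$ be the pullback of $\Aut F_\infty$ along $\St\to GL(\infty,\Z)$.
We have an extension
\begin{equation}
 1\to\IA_\infty\to G\to\St\to1. \label{eq4}
\end{equation}
By Galatius \cite{Gal}, $(B\Aut F_\infty)^+\simeq Q_0S^0$. The map $\pi_i^s\to K_i(\Z)$ is bijective for $i\leq2$ and injective for
$i=3$ \cite{Qui}. Therefore $BG^+$ and $B\St^+$ are the $2$-connected covers of $Q_0S^0$ and $BGL(\infty,\Z)^+$.
Since $K_3(\Z)=\Z/48$ \cite{LS} and $K_4(\Z)=0$ \cite{Rog}, the Hurewicz theorem gives
\begin{equation}
\begin{gathered}
 H_1(G)=H_2(G)=0,\qquad H_4(\St)=0,\\
 H_3(G)=\Z/24\hookrightarrow H_3(\St)=\Z/48.
\end{gathered}\label{eq5}
\end{equation}

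\begin{lem}\label{L2}
\begin{enumerate}
\item[(i)] If $p\neq q$, then $H_j(\St,T^{p,q})=0$ for all $j$.
\item[(ii)] Let $\Sigma_p$ permute the factors $H$ of $T^{p,p}$. The $p!$ complete contractions identify $H_0(\St,T^{p,p})$ with
$\Z[\Sigma_p]$. The groups $H_1(\St,T^{p,p})$ and $H_2(\St,T^{p,p})$ vanish, and there is an exact sequence of $\Sigma_p$-modules
\[ (\Z/2)[\Sigma_p]^{\oplus p}\to H_3(\St,T^{p,p})\to(\Z/48)[\Sigma_p]\to0. \]
\item[(iii)] $H_3(\St,U)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F$ and $F'$ be a contravariant and a covariant polynomial functor on finitely generated free abelian groups, with free
values. By Scorichenko's theorem \cite{FP2,Dja}, the homology of the homotopy fiber of $B\St\to B\St^+$ with coefficients in
$F\otimes F'$ is $\Tor_*(F,F')$, computed in the functor category. As $B\St^+$ is $2$-connected, we get
$H_j(\St,F\otimes F')=\Tor_j$ for $j\leq1$, and an exact sequence
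\[ \Tor_3\to H_3(\St,F\otimes F')\to H_3(\St)\otimes\Tor_0\to\Tor_2\to H_2(\St,F\otimes F')\to0. \]

For $F=(H^*)^{\otimes q}$ and $F'=H^{\otimes p}$, apply the sum-diagonal adjunction and Pirashvili's vanishing lemma.
They show that $\Tor_*$ is the homology of a sum of copies of $C^{\otimes p}$, indexed by the bijections from $q$ letters to $p$ letters.
Here $C$ is a free complex computing the Mac Lane homology of $\Z$, which is $\Z,0,0,\Z/2$ in degrees $0,1,2,3$ \cite{FP1}.
This proves (i) and (ii).

By \cite{FP1}, $\mathrm{Ext}^j(H,\Lambda^2H)$ is $\Z/2$ for $j\equiv2\pmod4$ and zero otherwise.
Dually, $\Tor_j(H^*,\Lambda^2H)$ vanishes unless $j\equiv1\pmod4$. This proves (iii).
\end{proof}

Let $\mathcal{P}(p,q)$ be the set of partitions of $\{1,\ldots,q\}$ into non-empty blocks, $p$ of which carry the labels
$1,\ldots,p$. The rational form of the next lemma is a theorem of Lindell \cite{Lin}. We obtain the integral form by the
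method of Randal-Williams \cite{RW}.

\begin{lem}\label{L3}
$H_j(G,T^{p,q})\cong H_{j-q+p}(G)\otimes\Z[\mathcal{P}(p,q)]$.
\end{lem}

\begin{proof}
Let $Y$ be a simply connected based space. Let $\mathcal{G}_n^p(Y)$ be the classifying space for based graphs $\Gamma$ of rank $n$,
up to homotopy equivalence, equipped with $p$ further points and a based map $f:\Gamma\to Y$. It fibers over $B\Aut F_n$ with
fiber $\Gamma^p\times\mathrm{Map}_*(\Gamma,Y)$. Randal-Williams \cite{RW} proved that the natural map
$\mathcal{G}_\infty^0(Y)\to Q_0(Y_+)\simeq Q_0S^0\times QY$ is an integral homology equivalence.
We claim that the same holds for
\begin{equation}
 \mathcal{G}_\infty^p(Y)\to B\Aut F_\infty\times QY\times Y^p, \label{eq6}
\end{equation}
whose last component evaluates $f$ at the $p$ points.

It suffices to compare the homotopy fibers over $Y^p$. Let $Z$ be the homotopy fiber of $f$, which is connected, and let
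$Z_n^s\to\mathcal{G}_n^0(Y)$ be the fibration with fiber $Z^s$. Its homology splits into summands indexed by the subsets of
$\{1,\ldots,s\}$. Let $\rho_j(n,s)\subset H_j(Z_n^s)$ be the summand killed by all $s$ forgetful maps.
We must show that $\rho_j(\infty,s)=0$ for $s\geq1$. This is clear for $s>j$, and we use descending induction on $s$.

A point of $Z$ is a point $y\in\Gamma$ with a path from $f(y)$ to the base point. Joining $y$ to the base point by a new edge,
mapped to $Y$ by this path, gives a map $b:Z_n^{s+1}\to Z_{n+1}^s$ which uses up the last point.
Let $\delta:Z_n^s\to Z_n^{s+1}$ repeat the last point. Sliding the $s$-th point along the new edge, we see that $b\delta$ is
homotopic to a map whose $s$-th point is the base point. For $x\in\rho_j(n,s)$, the class $\delta_*x$ is the sum of the two copies of
$x$ indexed by $\{1,\ldots,s\}$ and $\{1,\ldots,s-1,s+1\}$ and of a class $x'\in\rho_j(n,s+1)$.
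Taking the component of $b_*\delta_*x$ in $\rho_j(n+1,s)$, we find that the stabilization of $x$ is the component of $-b_*x'$.
By induction $x'$ dies after stabilization, and hence so does $x$. This proves the claim.

The map (\ref{eq6}) remains a homology equivalence on the double covers defined by the determinant.
Indeed, the deck transformation is represented by the inversion of $x_k$ for any $k$, so it acts trivially on the homology of
both covers. The first non-zero relative homology group would therefore have non-zero coinvariants.
The pullback of (\ref{eq6}) to $BG$ is then a homology equivalence as well, since $G$ is a central extension of the kernel
of the determinant.

Now take $Y=(S^m)^q$ with $m$ large. On both sides, consider the summand of the homology which is killed by collapsing any one
sphere and by moving any one of the $p$ points to the base point. The reduced homology of $\mathrm{Map}_*(\Gamma,S^m)$ below
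degree $2m-2$ is $H^*$, in degree $m-1$. So on the left the summand is $H_j(G,T^{p,q})$ in degree $j+p+q(m-1)$, for $j$ small
compared with $m$. By the Snaith splitting, the corresponding summand of $H_*(QY\times Y^p)$ below degree $(q+1)m$ is
$\Z[\mathcal{P}(p,q)]$, in degree $qm$. Comparing the two sides, we obtain the lemma.
\end{proof}

For $T=T^{p,q}$ and an $\St$-module $M$, we write
\[ h_j(M):=H_j(\St,M\otimes T), \]
and call $w:=q-p$ the \emph{weight}. A statement on $h_j$ refers to all $T$ unless $T$ or its weight is specified.
By Lemma \ref{L2}, if $M$ is a quotient of $T^{a,b}$, then $h_0(M)$ vanishes outside the weight $a-b$.

\begin{lem}\label{L4}
\begin{enumerate}
\item[(i)] $h_1(P)=0$, and $h_1(M)=h_2(M)=0$ for $M=H/2$, $\g$, $\tU$ and $L$.
\item[(ii)] $h_2(U)=0$, and the connecting map $h_1(U)\to h_0(\g)$ of (\ref{eq2}) is bijective.
\item[(iii)] $h_0(X)=0$ for $w\neq2$. For $w=2$, we have $h_0(X)\cong h_0(W)$, and this group has rank $\sharp\mathcal{P}(p,q)$.
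\end{enumerate}
\end{lem}

\begin{proof}
Let $M=N\otimes_\Sigma T^{a,b}$, where $\Sigma\subset\Sigma_a\times\Sigma_b$ and $N$ is a $\Sigma$-module.
Suppose that $\Sigma$ permutes the complete contractions of $T^{a,b}\otimes T$ freely. By Lemma \ref{L2}, the derived tensor product
$N\otimes_\Sigma^{\mathbf{L}}T^{a,b}$ has $h_1=h_2=0$. Hence
\[ h_0(M)=N\otimes_\Sigma h_0(T^{a,b}),\qquad h_1(M)=0, \]
and also $h_2(M)=0$ if $\Tor_1^\Sigma(N,T^{a,b})=0$.

The action is free whenever $\Sigma\subset\Sigma_a$. This settles $H/2$ and $\g$, and also $\tL H$ and $\tU$, since
$H_1(\Sigma_2,\mathrm{sgn})=0$. For $D$, take the multilinear part $N=\mathrm{Lie}(3)$ of the free Lie ring. It is free over $\Sigma_2$,
and the exact sequence $0\to\mathrm{sgn}\to\mathrm{Ind}_{\Sigma_2}^{\Sigma_3}\mathrm{sgn}\to N\to0$ then gives
$H_0(\Sigma_3,N)=H_1(\Sigma_3,N)=0$. Thus $N\otimes_{\Sigma_3}T^{3,1}=D$ and $\Tor_1=0$, so that $h_1(D)=h_2(D)=0$.

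The module $P$ arises from $T^{4,2}$ and a sign character of the dihedral group of order $8$. In a complete contraction, some of
the four factors $H$ is paired with a factor of $T$. An element fixing the contraction therefore does not interchange the two copies
of $\tU$. So it lies in $\Sigma_4$, and is trivial. Hence $h_1(P)=0$.

The map $\Phi$ is surjective on every $h_j$. Indeed, a given cycle involves only the indices $1,\ldots,m$ for some $m$, and
$y\otimes z\mapsto e_{m+1}^*\otimes[[e_{m+1},y],z]$ is a section of $\Phi$ on these indices which commutes with $GL(m,\Z)$.
So $h_1$ and $h_2$ vanish on $\ker\Phi$, and hence on $L$, which is an extension of $\tL H$ by $\ker\Phi$.
This proves (i). Part (ii) follows, because $h_0(\g)$ and $h_0(\tU)$ live in different weights.

By (i), the sequence $0\to h_0(X)\to h_0(\Omega)\to h_0(L)\to0$ is exact, and $h_0(K)\subset h_0(V)$ lives in weight $1$.
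This proves (iii) except for the rank. For $q=p+2$ the rank is
\[ \frac{(p+4)!}8-\frac{(p+3)!}3+\frac{(p+2)!}2
   =q!\,\Big\{\frac p6+\frac14\binom p2+\frac p2+\frac12+\frac12\Big\}. \]
The five terms on the right count the elements of $\mathcal{P}(p,q)$ whose blocks, apart from labelled singletons, are respectively a
labelled triple, two labelled pairs, a labelled pair and an unlabelled singleton, two unlabelled singletons, and an unlabelled pair.
\end{proof}

\vspace{0.5em}

Finally we give a vanishing criterion. Let $GL_{>m}$ be the general linear group on the $e_i$ with $i>m$.
We call a $GL(\infty,\Z)$-module \emph{smooth} if each element is fixed by some $GL_{>m}$. Note that an $\St$-equivariant map between
smooth modules is $GL(\infty,\Z)$-equivariant. A smooth module is \emph{polynomial} if it is finitely generated over the
group $\Sigma_\infty$ of permutation matrices. Finitely generated FI-modules over $\Z$ are noetherian \cite{CEFN}, so
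subquotients of polynomial modules are polynomial.

\begin{lem}\label{L5}
If $M$ is polynomial and $h_0(M)=0$ for all $T$, then $M=0$.
\end{lem}

\begin{proof}
Suppose that $M\neq0$. Passing to a quotient, we may assume that $M$ is simple. The subgroups fixed by the $GL_{>m}$ form a functor on
the category $\mathbf{S}$ of finitely generated free abelian groups and injections with a chosen complement. It has direct limit $M$,
and it is weakly polynomial in the sense of \cite{DV}, say of degree $e$.

Djament and Vespa \cite{DV} proved that the weakly polynomial functors on $\mathbf{S}$ of degree at most $e$, modulo those of smaller
degree, form the same category as the corresponding quotient for bifunctors on free abelian groups.
The latter is the product of the categories of $\Z[\Sigma_a\times\Sigma_b]$-modules with $a+b=e$, and $T^{a,b}$ corresponds to the regular
module. A simple module embeds in $(\Z/\ell)[\Sigma_a\times\Sigma_b]$ for some prime $\ell$. Hence $M$ maps non-trivially to the
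quotient of $T^{a,b}/\ell$ by a submodule of degree less than $e$.

Such a submodule is zero. For, given a non-zero tensor, we can add suitable new basis vectors to the $e_i$ and new dual basis vectors
to the $e_j^*$ which occur in it, and obtain a tensor containing a monomial with $e$ distinct indices. This tensor survives in the
$e$-th difference functor. Thus $M$ maps non-trivially to $T^{a,b}/\ell\subset\Hom(T^{b,a},\Q/\Z)$, and so $h_0(M)\neq0$ for $T=T^{b,a}$.
\end{proof}

\section{The proof of the main theorem}\label{S3}

Set $M_n:=H_2(\IA_n)$ and $M:=M_\infty$. By Lemma \ref{L1}, and since $W$ is a free abelian group, Theorem \ref{T1} follows from

\begin{thm}\label{T2}
For all sufficiently large $n$, the natural map $M_n\to W$ lifts to an isomorphism $M_n\cong X$ of $GL(n,\Z)$-modules.
\end{thm}

We deduce this from three propositions. The first is

\begin{prop}\label{P1}
The FI-module $(M_n)_{n\geq8}$ is finitely generated. In particular, $M$ is polynomial.
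\end{prop}

For the other two we take $n=\infty$. Let $\iota:\Lambda^2U\to U\otimes U$ be the map induced by $1-\tau$.
For a module $N$ equipped with a map to $\Lambda^2U$, such as $M$, $X$ or $\Omega$, define
\[ \alpha:h_1(N)\to h_1(\Lambda^2U)\xrightarrow{\ \iota\ }h_1(U\otimes U)\to h_0(\g\otimes U), \]
where the last arrow is the connecting map of the tensor product of (\ref{eq2}) with $U$. The map $\iota$ is covered by
\begin{equation}
 P\to\tU\otimes U,\qquad u\wedge v\mapsto u\otimes\bar v-v\otimes\bar u, \label{eq7}
\end{equation}
which sends $A\wedge u$ to $A\otimes\bar u$ and $\sq(u)$ to $0$.

\begin{prop}\label{P2}
\begin{enumerate}
\item[(i)] $h_0(M)=0$ for $w\neq2$, and $h_0(M)\cong\Z[\mathcal{P}(p,q)]$ for $w=2$.
\item[(ii)] The map $\alpha:h_1(M)\to h_0(\g\otimes U)$ is surjective. For $T=T^{1,2}$, its kernel is $2h_1(M)$.
\item[(iii)] $H_1(\St,M)=0$.
\end{enumerate}
\end{prop}

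\begin{prop}\label{P3}
The natural map $M\to W$ lifts to an equivariant map $\varphi:M\to X$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{T2}]
First, $h_0(\varphi)$ is bijective. Indeed, both sides vanish for $w\neq2$. For $w=2$, by Lemma \ref{L4} (iii) and the surjectivity of
$M\to W$, it is a surjection from a free abelian group onto a group of the same finite rank.

Next we show that $h_1(\varphi)$ is surjective. Since $h_2(L)=h_1(P)=0$, we have injections
\[ h_1(X)\hookrightarrow h_1(\Omega)\hookrightarrow h_0(\mathrm{Im}\,\mu), \]
and $\alpha$ is their composite with the map $h_0(\mathrm{Im}\,\mu)\to h_0(\g\otimes U)$ induced by (\ref{eq7}).
The composite $\g\otimes\tU\twoheadrightarrow\mathrm{Im}\,\mu\to\g\otimes U$ is the natural projection. It is bijective on $h_0$, because
$h_0(\g\otimes\g)$ lives in weight $0$ and $h_0(\g\otimes\tU)$ in weight $1$. Hence $\alpha$ is injective on $h_1(X)$.
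As it is surjective on $h_1(M)$, the map $h_1(\varphi)$ is surjective.

By Lemma \ref{L5}, the cokernel of $\varphi$ is zero. Then $h_0(\ker\varphi)=0$ by the long exact sequence, and so $\ker\varphi=0$ by
Proposition \ref{P1} and Lemma \ref{L5}.

Finally, the elements of $\Omega$ fixed by $GL_{>n}$ form the module $\Omega$ of rank $n$, as one sees from the filtration with quotients
$\Lambda^2U$, $U/2$ and $\Z/2$. So $\varphi$ comes from equivariant maps of $M_n$ to the module $X$ of rank $n$. These form a map of finitely
generated FI-modules which is bijective in the limit. Its kernel and cokernel are finitely generated \cite{CEFN}, and therefore vanish
for large $n$.
\end{proof}

\subsection{The proof of Proposition \ref{P1}}

In this subsection $n\geq8$ is finite, and ``bounded'' means bounded independently of $n$.
For $v\in H$ and $\eta\in H^*$ with $\eta(v)=0$, let $t(v,\eta)$ be the transvection $y\mapsto y+\eta(y)v$.
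Those with a fixed $v$ form an abelian group $R(v)$, and those with a fixed $\eta$ form an abelian group $C(\eta)$.
We denote the augmentation ideal of a group $S$ by $I(S)$.

A $GL(n,\Z)$-module is called \emph{unipotent} here if it is killed by a bounded power of $I(R(v))$ and of $I(C(\eta))$ for all $v$ and $\eta$.
This property holds for $H$ and $H^*$, and passes to subquotients, extensions and tensor products.
The main point is to show that $M_n$ is unipotent.

\step{0} We need the following fact on the Heisenberg group.

\begin{lem}\label{L6}
For each $k$ there is a $k'$ with the following property. Let $a$ and $b$ be automorphisms of an abelian group which commute with
$t=[a,b]$. If $(a-1)^kz=(b-1)^kz=0$, then $(t-1)^{k'}z=0$.
\end{lem}

\begin{proof}
Let $N$ be the universal cyclic module with these relations. It is generated over $\Z[t^{\pm1}]$ by the $a^ib^jz$ with $0\leq i,j<k$.
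If $t-1$ is not nilpotent on $N$, we can specialize $t$ to an element $\zeta\neq1$ of an algebraically closed field so that $N$ stays
non-zero. The semisimple part of $a$ then fixes $z$ and conjugates $b$ to $\zeta b$. So $z$ is killed by both $(b-1)^k$ and
$(\zeta b-1)^k$, and hence $z=0$. This is a contradiction.
\end{proof}

\step{1} Let $F$ be a free group of rank at least $6$. In this step, $H$, $U$ and $\IA$ refer to $F$.
Set $B:=F'/F''$, which is a $\Z[H]$-module, and $\Pi:=F\rtimes\IA$. Conjugation on $F$ defines a surjection $\pi:\Pi\to\IA$, through
which $\Pi$ acts $\Z[H]$-linearly on $B$.

\begin{lem}\label{L7}
The module $Q:=H_1(\Pi,B)$ is killed by $I(H)^3$ and is unipotent.
\end{lem}

\begin{proof}
For $i=1,2$, let $\Pi_i$ be the centralizer of $x_i\in F$ in $\Pi$, that is, the preimage under $\pi$ of the stabilizer of $x_i$.
These two groups generate $\Pi$, since a Magnus generator moves only one basis element. As $x_i$ is central in $\Pi_i$, the element
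$x_i-1$ kills $H_1(\Pi_i,B)$.

Given $j,k,l$, choose $m\geq3$ different from them. The automorphism $x_m\mapsto x_m[x_j,x_k]$ lies in $\Pi_1\cap\Pi_2$, and changes
$[x_m,x_l]\in B$ by a unit multiple of $(x_l-1)[x_j,x_k]$. So $I(H)$ kills $H_0(\Pi_1\cap\Pi_2,B)$.
By the Mayer-Vietoris sequence of the amalgam of $\Pi_1$ and $\Pi_2$, the ideal $(x_1-1)(x_2-1)I(H)$ kills $Q$.
The same holds for every basis of $F$, and the resulting products $(x_1-1)(x_2-1)$ generate $I(H)^2$. Hence $I(H)^3Q=0$.

It remains to show that $Q/I(H)Q$ is unipotent. The two spectral sequences of $\Pi\times H$ give exact sequences
\begin{gather*}
 H_2(H,H_0(\Pi,B))\to Q/I(H)Q\to H_1(\Pi\times H,B),\\
 H_1(H,B)\to H_1(\Pi\times H,B)\to H_1(\Pi,H_0(H,B)).
\end{gather*}
Here $H_0(\Pi,B)=H_0(H,B)=\Lambda^2H$, $H_1(H,B)=\Lambda^3H$ and $H_1(\Pi)=H\oplus U$. So all the terms are unipotent.
\end{proof}

\step{2} Fix an index $a$, and let $F\subset F_n$ be generated by the $x_i$ with $i\neq a$. Let $J_a\subset\IA_n$ consist of the
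automorphisms which preserve $F$ and send $x_a$ into $Fx_aF$. Then $J_a\cong F'\rtimes\Pi$. Since $F'$ is free, we get an exact sequence
\[ 0\to Q\to H_2(J_a)\to H_2(\Pi)\to0. \]
The group $C(e_a^*)\cong H_1(F)$ acts on it by conjugation with the automorphisms $x_a\mapsto x_ay$, $y\in F$.
The action is trivial on $H_2(\Pi)$, and is given by the module structure on $Q$. Hence
\begin{equation}
 I(C(e_a^*))^4\,H_2(J_a)=0. \label{eq8}
\end{equation}
The kernel of $H_2(J_a)\to H_2(\IA(F))$ is an extension of $H_1(\IA(F))\otimes H_1(F)$ by $Q$. So its image $M^{(a)}\subset M_n$ is unipotent
as a $GL(H_1(F))$-module. Similarly, the kernel of the map $H_2(F_n\rtimes\IA_n)\to M_n$ induced by the standard projection is $U\otimes H$.
Its image $M^{(0)}\subset M_n$ under $\pi$ is a unipotent $GL(n,\Z)$-module.

\step{3} Day and Putman \cite{DP} proved that $M_n$ is generated as a $GL(n,\Z)$-module by the classes of their basic commutator
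relators H1--H9. Up to renaming the basis there are finitely many of these, and each involves at most six basis elements.
We use only the following feature of their list. Each relator is a product of commutators of elements of a subgroup of one of two kinds,
where $f$ is a Magnus generator.
\begin{enumerate}
\item[(a)] The subgroup generated by $f$ and the kernel of $J_a\to\IA(F)$, where $f$ does not involve $x_a$. This covers H1--H3 and H5--H7.
\item[(b)] The subgroup $F_S\rtimes\langle f\rangle$ of $\IA(F_S)$ generated by $f$ and the inner automorphisms of $F_S$. Here $F_S$ is generated
by a set $S$ of three or four basis elements, which contains those involved in $f$. This covers H4, H8 and H9.
\end{enumerate}
Since $H_2(\langle f\rangle)=0$, a class of the kind (a) lies in $M^{(a)}$.

In the case (b), compare the inclusion $F_S\rtimes\langle f\rangle\to\IA_n$ with the homomorphism which sends $F_S$ to inner automorphisms
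of the whole of $F_n$. The latter maps $H_2$ into $M^{(0)}$. Both homomorphisms take values in the group $F_S^{\,n-\sharp S}\rtimes\IA(F_S)$,
where the factors $F_S$ conjugate the remaining basis elements, and they agree after projection to $\IA(F_S)$.
The kernel of this projection on $H_2$ is spanned by classes which involve one or two of the factors $F_S$, and each of these lies in
some $M^{(a)}$.

Consequently $M_n$ is generated as a $GL(n,\Z)$-module by $M^{(0)}$ and by classes $z\in M^{(a)}$, $a\leq6$, which come from $M_6$.

\step{4} Fix such a class $z$. It is fixed by $GL_{>6}$. Call an abelian subgroup $S\subset GL(n,\Z)$ \emph{good} if a bounded power of
$I(S)$ kills $z$. A subgroup of the product of boundedly many commuting good groups is good. For $i\leq6$, set
\[ R_i:=\langle t(e_i,e_k^*)\mid k>6\rangle,\qquad C_i:=\langle t(e_k,e_i^*)\mid k>6\rangle. \]
By Step 2, the groups $R_i$ and $C_i$ are good for $i\neq a$, and so is $C_a$.

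To treat $R_a$, put $t_k:=t(e_a,e_k^*)$. Since $\IA_6\subset J_k$, we have $(t_k-1)^4z=0$ by (\ref{eq8}).
For distinct $k,l,m>6$, the lifts $x_k\mapsto x_kx_a$, and so on, normalize the subgroup $(F_6')^3\rtimes\IA_6$, whose three factors multiply
$x_k$, $x_l$ and $x_m$ on the right. In the homology of this subgroup, $(t_k-1)(t_l-1)(t_m-1)z$ is killed by each of the three maps which
forget a factor. The summand with this property vanishes in degrees less than $3$. Hence $I(R_a)^7z=0$, and $R_a$ is good.

Now we show that $R(v)$ is good for every $v\neq0$, with a bound independent of $v$. Using $GL_{>6}$, we may assume that
$v\in\langle e_1,\ldots,e_7\rangle$. The elements $t(v,\eta)$ with $\eta\in\langle e_k^*\mid k>7\rangle$ form a good group, since it lies in the
commuting product of subgroups of $R_1,\ldots,R_6$ and $GL_{>6}$. The group $R(v)$ is generated by this group and six elements
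\[ t(v,\eta)=[t(v,e_8^*),t(e_8,\eta)],\qquad\eta\in\langle e_1^*,\ldots,e_7^*\rangle. \]
Both entries of the commutator generate good groups, and hence so does $t(v,\eta)$ by Lemma \ref{L6}.
Thus $R(v)$ is good. By the transposed argument, so is every $C(\eta)$.
These two families of subgroups are closed under conjugation, so Step 3 shows that $M_n$ is unipotent.

\step{5} The ring $\Z$ has stable rank two. Hence, for $m\geq3$, left multiplication by five elements of the groups $R(e_i)$ and
$C(e_i^*)$ takes any element of $GL(m,\Z)$ into $GL_{>1}$. Therefore every $g\in GL(n,\Z)$ can be written as $g_1\cdots g_{30}\,g'$, where
$g'\in GL_{>6}$ and each $g_l$ lies in some $R(e_i)$ or $C(e_i^*)$. By Step 4, each $g_l$ acts on $M_n$ as a polynomial of bounded degree
in elementary matrices. So $M_n$ is spanned by the images of finitely many fixed classes from $M_6$ under words of bounded length in
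elementary matrices. Up to permutation of the indices there are only finitely many such words.
Proposition \ref{P1} follows. \qed

\subsection{The proof of Proposition \ref{P2}}

We return to $n=\infty$, and use the spectral sequence
\[ E^2_{i,j}=h_i(H_j(\IA_\infty))\Longrightarrow H_{i+j}(G,T) \]
of (\ref{eq4}). By Lemma \ref{L4}, we have $E^2_{2,1}=0$ and $E^2_{1,1}\cong h_0(\g)$.
Let $\varepsilon\in H^2(\St,U)$ be the class of the extension $G/[\IA_\infty,\IA_\infty]$. The differential $d^2$ on the bottom row is the
cap product with $\varepsilon$.

\step{1} We prove (i). If $w\neq0$, the bottom row and $E^2_{1,1}$ vanish. So $h_0(M)\cong H_2(G,T)$, and the assertion follows from
Lemma \ref{L3} and (\ref{eq5}).

Let $T=T^{p,p}$. Then $H_2(G,T)=0$, and so the map
\begin{equation}
 d^2:H_3(\St,T)\to h_1(U)\cong h_0(\g)\cong(\Z/2)^{\oplus(p+1)!} \label{eq9}
\end{equation}
is surjective. By Lemma \ref{L2}, its source has order at most $48^{p!}\,2^{p\cdot p!}=24^{p!}\,2^{(p+1)!}$. Hence its kernel has order at most
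$24^{p!}$.

On the other hand, for $\sigma\in\Sigma_p$, the tensor $e_1\otimes\cdots\otimes e_p\otimes e_{\sigma(1)}^*\otimes\cdots\otimes e_{\sigma(p)}^*$
is fixed by the copy of $G$ on the indices greater than $p$. By (\ref{eq5}), the image of the map $H_3(G,T)\to H_3(\St)^{\oplus p!}$ given by
the complete contractions therefore contains $(\Z/24)^{\oplus p!}$. So the whole kernel of (\ref{eq9}) survives, and $d^3$ vanishes on it.
Thus $h_0(M)=E^2_{0,2}$ injects into $H_2(G,T)=0$.

\step{2} We prove that $\alpha$ is surjective. We may assume that $w=1$, since otherwise the target is zero.
The composite $M\to\Lambda^2U\to U\otimes U$ is the reduced coproduct of $H_*(\IA_\infty)$. By the Leibniz rule in the spectral sequence of
$G\times_{\St}G$, the differential $d^2:h_3(U)\to h_1(M)$ satisfies
\[ \iota_*d^2(y)=\pm\,\varepsilon\cap y\pm\tau_*(\varepsilon\cap y)\in h_1(U\otimes U), \]
where $\varepsilon$ contributes the first factor $U$ of $\varepsilon\cap y$.

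Let $y$ come from $y'\in h_3(T^{2,1})$ under the projection $T^{2,1}\to\tU\to U$. Then $\tau_*(\varepsilon\cap y)$ lifts to $h_1(\tU\otimes U)$, and so
is killed by the connecting map. Hence $\alpha(d^2y)$ is, up to sign, the image of $y'$ under
\[ h_3(T^{2,1})\xrightarrow{\ \varepsilon\cap\ }h_1(U\otimes T^{2,1})\cong h_0(\g\otimes T^{2,1})\twoheadrightarrow h_0(\g\otimes U). \]
The first arrow is the surjection (\ref{eq9}) for the module $T^{2,1}\otimes T$ of weight $0$. So $\alpha$ is surjective.

\step{3} Let $T=T^{1,2}$. We have $H_3(G,T)=0$ by Lemma \ref{L3}, and the bottom row vanishes. So $h_1(M)$ is a quotient of $h_3(U)$.
In this weight $h_*(\g)=0$, and hence $h_3(U)=h_3(\tU)$ and $h_1(U)=0$. The exact sequences
\[ 0\to U\to T^{2,1}\to H^*\otimes S^2H\to0,\qquad0\to H^*\otimes S^2H\xrightarrow{1+\tau}T^{2,1}\to\tU\to0 \]
show first that $h_2(H^*\otimes S^2H)=0$, and then that $h_3(\tU)$ is a quotient of the cokernel of $1+\tau$ on $H_3(\St,T^{3,3})$.
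By Lemma \ref{L2}, the group $H_3(\St,T^{3,3})$ is generated by four elements over $\Z[\Sigma_3]$. Therefore $h_1(M)$ is generated by $12$ elements.
Since $h_0(\g\otimes U)$ is a $\Z/2$-vector space of dimension $4!/2=12$, the surjection $\alpha$ has kernel $2h_1(M)$. This proves (ii).

\step{4} Finally let $T=\Z$. Then $E^2_{3,1}=0$ by Lemma \ref{L2} (iii), and $E^2_{4,0}=0$ by (\ref{eq5}). So $H_1(\St,M)=E^2_{1,2}$ survives to a
subquotient of the kernel of $H_3(G)\to H_3(\St)$. This kernel is zero by (\ref{eq5}), which proves (iii). \qed

\subsection{The proof of Proposition \ref{P3}}

Let $E$ be the fiber product of $P/(\g\wedge\g)$ and $M$ over $\Lambda^2U$. Since (\ref{eq2}) splits over $\Z$, there is an exact sequence
\[ 0\to(\g\otimes U)\oplus U/2\to E\to M\to0, \]
in which the two summands are embedded by $A\otimes\bar u\mapsto A\wedge u$ and by $\sq$.
By (\ref{eq7}), the connecting map on $h_1(M)$ has the form $(\alpha,\beta)$.

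Set $\bar E:=E/(U/2)$. By Proposition \ref{P2} (i) and (ii), $h_0(\bar E)=0$ for $w\neq2$. Since
$T^{a,b}\otimes\Q/\Z$ embeds in $\Hom(T^{b,a},\Q/\Z)$, we obtain
\begin{equation}
 \Hom_{\St}(\bar E,\,T^{a,b}\otimes\Q/\Z)=0\qquad\text{for }a-b\neq2. \label{eq10}
\end{equation}

\step{1} We construct an equivariant retraction $s:E\to U/2$. Let $T=T^{1,2}$ and $T^\vee:=\Hom(T,\Q/\Z)$.
By Proposition \ref{P2} (ii), $\beta$ vanishes on the kernel of $\alpha$. This means that $h_0(U/2)\to h_0(E)$ is injective.
As $\Hom_{\St}(N,T^\vee)=\Hom(h_0(N),\Q/\Z)$ for every module $N$, the embedding
\[ U/2\subset T^{2,1}/2\subset T^{2,1}\otimes\Q/\Z\subset T^\vee \]
extends to an equivariant map $s:E\to T^\vee$.

The values of $s$ are fixed by some $GL_{>m}$. By Lemma \ref{L2}, the elements of $T^\vee$ with this property form the module
\begin{equation}
 (T^{2,1}\oplus H\oplus H)\otimes\Q/\Z, \label{eq11}
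\end{equation}
where the two copies of $H$ come from the two contractions $T\to H^*$. The quotient of (\ref{eq11}) by $U/2$ has a filtration with quotients
$(H\oplus H)\otimes\Q/\Z$, $T^{2,1}\otimes\Q/\Z$, $U/2$ and $\g$. By (\ref{eq10}), $\bar E$ has no non-zero map to any of them.
Hence $s$ takes its values in $U/2$.

\step{2} We determine the restriction $\lambda:\g\otimes U\to U/2$ of $s$. By Lemma \ref{L2}, the equivariant maps $\g\otimes U\to T^\vee$ have a
basis of $12$ complete contractions. Six of them factor through the two copies of $H$ in (\ref{eq11}). The $\tau$-invariant combinations of the
other six give
\[ \lambda(A\otimes u)=c_1(A\otimes1+1\otimes A)\circ u+c_2\,u\circ A+c_3\,A\wedge\dv u+c_4\tr(A)\,u \]
with $c_i\in\Z/2$. Here $A\wedge\dv u$ is the map $y\mapsto Ay\wedge\dv u$.

Take a large $m$ and distinct $i,j,k>m$, and put $u:=e_i^*\otimes(e_j\wedge e_k)\in\tU$. The Magnus generator $x_i\mapsto x_i[x_j,x_k]$ commutes with
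$\Aut F_m$. The Pontryagin product with it is a $GL(m,\Z)$-equivariant map $H_1(\IA_m)\to M$, $\bar v\mapsto\bar v\times\bar u$, which covers
$\bar v\mapsto\bar v\wedge\bar u$. So the coefficient of $\bar u$ in $s(v\wedge u,\bar v\times\bar u)$ is a $GL(m,\Z)$-invariant linear form in $v$ on the
module $\tU$ of rank $m$. Its value at $v=A\in\g$ is $c_4\tr(A)$. Since $H_0(\St,\tU)=0$ and $m$ is large, we get $c_4=0$.

Next, the image of $M$ in $\Lambda^2U$ is killed by the bracket. So $\psi$ induces a map $E\to H/2$.
By (\ref{eq3}), it agrees with $\dv\circ s$ on $U/2$, and hence everywhere by (\ref{eq10}). Thus
\[ \dv\lambda(A\otimes u)=A(\dv u). \]
Put $\nu(A,u):=\dv(u\circ A)$. The divergences of the first three terms of $\lambda$ are $c_1$, $c_2$ and $c_3$ times
\[ \nu(A,u)+A(\dv u),\qquad\nu(A,u),\qquad\tr(A)\dv u+A(\dv u). \]
The maps $\nu(A,u)$, $A(\dv u)$ and $\tr(A)\dv u$ are linearly independent. Therefore $c_3=0$ and $c_1=c_2=1$.
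In other words, $\lambda(A\otimes\bar u)$ is the image of $A*u$ in $U/2$.

\step{3} Let $\bar\Omega:=\Omega/\sq(\g)$. It is the quotient of $P/(\g\wedge\g)$ by the elements $A\wedge u+\sq(A*u)$. By Step 2, the map
\[ E\to\bar\Omega,\qquad(y,z)\mapsto y+\sq(s(y,z)) \]
vanishes on $(\g\otimes U)\oplus U/2$. So it defines a lift $M\to\bar\Omega$ of the map $M\to\Lambda^2U$.

By Lemma \ref{L1}, the kernel of $\Omega\to\bar\Omega$ is the trivial module $\g/\mathfrak{sl}=\Z/2$. Pulling back, we get an extension $M'$ of $M$ by
$\Z/2$. Since $H_0(\St,M)=H_1(\St,M)=0$ by Proposition \ref{P2}, the map $\Z/2\to H_0(\St,M')$ is bijective, and the extension splits.
Hence we obtain a lift $\varphi:M\to\Omega$.

The composite of $\varphi$ with $\Omega\to L$ has trivial component in $D$, so it takes its values in $H/2$. It is zero, because $h_0(M)=0$ for
$T=H^*$. Therefore $\varphi$ maps $M$ into $X$. This proves Proposition \ref{P3}, and with it Theorem \ref{T1}. \qed

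\end{document}
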